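\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\BB}{\mathbb B}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\title[Newton polygons and nef anticanonical bundles]
{Constancy of Newton polygons of $F$-isocrystals on varieties with nef anticanonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every convergent $F$-isocrystal on a smooth projective variety $X$ with nef anticanonical bundle, over any perfect field of characteristic $p$, has constant Newton polygons. Hence smooth proper families of curves over $X$ are isotrivial. We also prove constancy for tame overconvergent $F$-isocrystals on the complement of a simple normal crossing divisor $\Delta$ when $-(K_X+\Delta)$ is nef.
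\end{abstract}

\maketitle

\section{Introduction}

The Newton polygon of an $F$-isocrystal can jump on a complete variety, but it cannot do so on an Abelian variety. In this paper we show that the canonical class alone accounts for this: whenever a Newton polygon jumps on a smooth projective variety, the canonical bundle has positive degree on some curve. We also prove the logarithmic form of this statement, and we apply it to families of curves.

\subsection{Problems}
Let $k$ be a perfect field of characteristic $p>0$. Let $K$ be a complete discretely valued field of characteristic $0$ with residue field $k$ and with a lift of the $q$-power Frobenius. Varieties over $k$ are geometrically connected.

N.~Tsuzuki asked for the varieties $X$ on which all convergent $F$-isocrystals have constant Newton polygons \cite[Problem 1.2]{Ts1}. The results closest to ours establish this property in the following cases.
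\begin{enumerate}
\item $X$ is an Abelian variety and $k$ is finite (Tsuzuki \cite[Theorem 3.7]{Ts1}).
\item $X$ is an Abelian variety and $k$ is perfect (M.~D'Addezio \cite[Theorem 1.1]{DA1}).
\item $X$ is smooth and projective, and $\mu_{\max}(\Omega^1_X)\le0$ for some polarization (J.~Baudin, Zs.~Patakfalvi and Y.~Zhang \cite[Theorem C]{BPZ}).
\end{enumerate}
The last paper also treats Gauss--Manin isocrystals when the \'etale fundamental group is virtually solvable. The proofs of (1) and (2) use the group law, and that of (3) uses numerically flat lattices.

In characteristic $0$ the inequality in (3) holds whenever $-K_X$ is nef \cite{Ou}. In characteristic $p$ it can fail even if $K_X\equiv0$. For example, a quasi-hyperelliptic surface has a nonzero $1$-form which vanishes along the curve of cusps. For $K_X\equiv0$ the inequality is known under further hypotheses, such as quasi-$F$-splitting \cite[Remark 1.7]{BPZ}.

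\begin{problem}
Does the nefness of $-K_X$ by itself force Newton polygons to be constant? Is there an analogue for open varieties?
\end{problem}

\subsection{Constancy results}
Let $\Delta$ be a reduced simple normal crossing divisor on a smooth projective variety $X$. We call an overconvergent $F$-isocrystal on $X\setminus\Delta$ \emph{tame} if, for some $d$ prime to $p$, its monodromy along $\Delta$ becomes unipotent after extracting $d$-th roots of local equations of the components of $\Delta$. We answer both questions affirmatively.

\begin{theorem}[Theorem \ref{main}]\label{intro}
Let $X$ be a smooth projective variety over a perfect field of characteristic $p$.
\begin{enumerate}
\item If $-K_X$ is nef, then every convergent $F$-isocrystal on $X/K$ has constant Newton polygons.
\item More generally, if $-(K_X+\Delta)$ is nef, then every tame overconvergent $F$-isocrystal on $(X\setminus\Delta)/K$ has constant Newton polygons.
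\end{enumerate}
\end{theorem}

There is no condition on $p$, on the dimension, on liftability or on ordinarity. Part (1) contains the theorems of Tsuzuki and D'Addezio and covers all smooth projective varieties with $K_X\equiv0$. Part (2) covers semi-Abelian varieties and complements of simple normal crossing anticanonical divisors. One can neither drop ``tame'' nor replace ``nef'' by ``big'' (Section \ref{sharp}). What we actually prove is that a jump produces a curve $C$ along which the Newton polygon jumps and which satisfies $(K_X+\Delta)\cdot C>0$ (Theorem \ref{curve}).

The idea is to compute in two ways the degree of the bundle of jets of functions on $X$ along a curve $C$. On the one hand, it is a positive multiple of $(K_X+\Delta)\cdot C$. On the other hand, we build a basis of this bundle. The Teichm\"uller digits of the solution matrix of the isocrystal behave like formal sections of a fixed line bundle with arbitrarily high order of vanishing, so their poles are negligible. They are highly divisible at the jumping points, because the solutions grow more slowly there, and this gives a positive contribution. The digits do not detect the directions in which the solutions are bounded. We treat the transcendental directions of this kind by Siegel's lemma. The algebraic ones form a family of projective varieties, and their contribution is small if $C$ has almost minimal degree in this family.

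Several ingredients have earlier sources. The link between slopes and logarithmic growth goes back to B.~Dwork. On curves, the growth rate in Proposition \ref{lower} follows from \cite{CT,Oh,Ts2}, and our proof rests on a theorem of D'Addezio \cite{DA2}. The auxiliary functions follow the pattern of algebraicity criteria for formal leaves \cite{Bo}. Working at the nef threshold of a relatively ample class is a familiar device for varieties with nef anticanonical bundle; see \cite{CH} and, in characteristic $p$, \cite{EP}.

\subsection{Application to the isotriviality of families of curves}
A family is isotrivial if its geometric fibers over closed points are all isomorphic. Tsuzuki deduced isotriviality from the constancy of Newton polygons, using work of A.~Tamagawa and M.~Sa\"idi. His criterion now gives the following.

\begin{corollary}[Section \ref{isotsec}]\label{isot}
Let $X$ be a smooth projective variety in characteristic $p$ with $-K_X$ nef. Then every smooth proper family of connected curves over $X$ is isotrivial. So is every polarized Abelian scheme over $X$ which has an ordinary fiber.
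\end{corollary}

\section{Growth of solutions}

In this section we estimate the Taylor isomorphism of an $F$-isocrystal from below on the open Newton stratum, and from above near the jumping locus. Until Theorem \ref{main} we assume that $k$ is algebraically closed, $K=W(k)[1/p]$ and $q=p$. We put $n=\dim X$.

\subsection{Log $F$-isocrystals}\label{logsec}
Fix an integer $d$ prime to $p$. Let $\cX\to X$ be the stack of $d$-th roots of the components of $\Delta$ and of finitely many line bundles. We allow the line bundles so that the components of the boundary of $\cX$ are again of this form. For Theorem \ref{intro}\,(1) one may take $\Delta=\emptyset$ and $\cX=X$ throughout.

The stack $\cX$ is tame and log \'etale over $X$. Over $X\setminus\Delta$ it is a Zariski locally trivial gerbe. It has a finite cover by a projective scheme, and every coherent sheaf on it is a quotient of a finite sum of line bundles.

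A \emph{chart} is an \'etale morphism $V=\Spec\bar A\to\cX$, with $V$ connected, together with \'etale coordinates $x_1,\dots,x_n$ in which the boundary is $x_1\cdots x_r=0$. Let $A$ be the $p$-adically complete lift of $\bar A$ given by the coordinates, with the Frobenius lift $\varphi(x_i)=x_i^p$. The embedding $x_i\mapsto[x_i]$ of $A$ into $\tilde A=W(\bar A^{\perf})$ gives a $p$-adically completed direct sum
\begin{equation}\label{sum}
\tilde A=\widehat{\bigoplus}_\beta\,A\,[x^\beta],\qquad\beta\in(\mathbb Z[1/p]\cap[0,1))^n .
\end{equation}

A \emph{log $F$-isocrystal} $\cM$ on $\cX$ is a compatible system, on all charts, of convergent log isocrystals with nilpotent residues and Frobenius structure. On a chart it is a finite projective $A[1/p]$-module $M$ with a log connection $\nabla$ and a horizontal isomorphism $\Phi:\varphi^*M\to M$. We write $\Phi_e:\varphi^{e*}M\to M$ for the iterates. We present $M$ as a direct summand of a free module, so that maps have matrices.

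We use two results of K.~Kedlaya \cite[Theorem 6.4.5, Proposition 5.3.1]{Ke1}. First, on a chart such objects are equivalent to $F$-isocrystals on the interior which are overconvergent, with unipotent monodromy, along the boundary. Second, overconvergent subobjects extend uniquely from dense open subsets of smooth varieties. Thus log $F$-isocrystals form an Abelian category, and an irreducible one remains irreducible as an overconvergent $F$-isocrystal on each dense open substack of the interior.

The module $\tilde M=M\otimes_A\tilde A$ is the value of $\cM$ on $\tilde A$ with its Teichm\"uller log structure. It does not depend on the coordinates, and it commutes with pull-back. Its fibers define a Newton polygon at every point of $X$, including the points of $\Delta$. On a component of the boundary, filter $\cM$ by the kernels of the powers of the residue. The associated graded object is a log $F$-isocrystal on that component, with the same Newton polygons.

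Consider a finite projective $\varphi$-module over $W(S^{\perf})[1/p]$, where $S$ is a domain, with generic slopes in $[\lambda_0,\lambda_1]$. Then
\begin{equation}\label{DM}
\ord_p\Phi_e\ge\lambda_0e-O(1),\qquad\ord_p\Phi_e^{-1}\ge-\lambda_1e-O(1).
\end{equation}
Indeed, $\ord_p$ can be computed at the geometric generic point, where the Dieudonn\'e--Manin theorem applies. Taking exterior powers, we see that Newton polygons go up under specialization and keep their end points, also on the boundary. So a generically isoclinic object is isoclinic everywhere, and constancy of Newton polygons passes to subquotients. Let $X^\circ\subset X\setminus\Delta$ be the set on which the Newton polygon is the generic one. It is open \cite[Theorem 2.3.1]{Ka}.

\begin{theorem}[{\cite[Theorem 1.2.2]{DA2}}]\label{hull}
Consider an overconvergent $F$-isocrystal with constant Newton polygons on a smooth variety over a perfect field. Each nonzero convergent subobject has the same smallest slope as the smallest overconvergent subobject which contains it.
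\end{theorem}

\subsection{Witt vectors of discs}
Let $P$ be a ring of characteristic $p$. By a \emph{valuation} on $P$ we always mean one with values in $[0,\infty]$; nonzero elements may have the value $\infty$. For an ideal $I$ we put $v(I)=\inf_{f\in I}v(f)$. A valuation extends uniquely to $P^{\perf}$, and
$$\tilde v\Bigl(\sum_ip^{-i}[t_i]\Bigr)=\inf_i\,(v(t_i)-i)$$
is a Gauss valuation on $W(P^{\perf})[1/p]$, with values in $(-\infty,\infty]$ \cite[Lemma 4.1]{Ke2}. It is monotone in $v$, and $\tilde v\circ\varphi=\widetilde{pv}$. We call the $t_i$ \emph{digits}.

\begin{lemma}\label{digit}
Let $u=\sum p^{-i}[t_i]$ and $u'=\sum p^{-i}[t'_i]$. If $\tilde v(u)\ge0$ and $\tilde v(u-u')\ge1$, then $v(t_i-t'_i)\ge i+1$ for all $i$.
\end{lemma}

\begin{proof}
The digit of $p^l$ in $[t]-[t']$ is a homogeneous polynomial of degree $p^l$ in the $p^l$-th roots of $t$ and $t'$. Hence
$$\tilde v([t]-[t']-[t-t'])\ge1+\min\{v(t),v(t')\}.$$
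Since $v(t_i),v(t'_i)\ge i$, it follows that $\tilde v(\sum p^{-i}[t_i-t'_i])\ge1$.
\end{proof}

Let $P=S[[y_1,\dots,y_n]]$, where $S$ is a domain over $k$, and let $\ord$ be the order in $y$. For $\rho>0$ let $w_\rho$ be the Gauss valuation attached to $\rho\ord$. Let $\BB(P)$ be the completion of $W(P^{\perf})[1/p]$ for all the $w_\rho$. Its elements have unique convergent expansions
$$u=\sum_{\beta\in\mathbb Z[1/p]^n_{\ge0}}c_\beta[y^\beta],\qquad c_\beta\in W(S^{\perf})[1/p],$$
and $w_\rho(u)=\min_\beta(\ord_pc_\beta+\rho|\beta|)$. The ring $\BB(P)$ is functorial for homomorphisms which respect the ideals $(y)$. If $v(y_i)\ge\rho$ for all $i$, then $\tilde v\ge w_\rho$, so $\tilde v$ extends to $\BB(P)$.

\subsection{The Taylor isomorphism}
Let $a:\bar A\to S$ be a point of a chart. Put $P_a=S[[y_1,\dots,y_n]]$, and let $b:\bar A\to P_a$ be the deformation of $a$ with
$$b(x_i)=a(x_i)(1+y_i)\quad(i\le r),\qquad b(x_i)=a(x_i)+y_i\quad(i>r).$$
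This is the pull-back of the log formal neighborhood of the diagonal of $X$. So $P_a$ is independent of the chart, and $(y)/(y)^2=a^*\Omega^1_X(\log\Delta)$.

Put $\eta_i=[1+y_i]-1$ for $i\le r$ and $\eta_i=[b(x_i)]-[a(x_i)]$ for $i>r$. Then $w_\rho(\eta_i)>0$ for all $\rho$. As $\cM$ is convergent, the Taylor series
$$m\longmapsto\sum_{\alpha\in\mathbb N^n}\frac{a^*\bigl(x_1^{\alpha_1}\cdots x_r^{\alpha_r}\nabla(\partial)^\alpha m\bigr)}{\alpha!}\,\eta^\alpha\qquad(m\in M)$$
defines an isomorphism $U_a:b^*\tilde M\otimes\BB(P_a)\to a^*\tilde M\otimes\BB(P_a)$. By the cocycle condition it is independent of the coordinates, and it commutes with pull-back and with change of $S$. As $\Phi$ is horizontal,
\begin{equation}\label{frob}
U_a=a^*\Phi_e\circ\varphi^e(U_a)\circ b^*\Phi_e^{-1}.
\end{equation}

We need globally defined matrix coefficients. For a line bundle $L$ on $\cX$, let $[L]$ be its Teichm\"uller lift to $W(\cO^{\perf})$.

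\begin{lemma}
There are finitely many line bundles $L_\alpha$ on $\cX$ and global sections $e_\alpha$ of $\tilde M\otimes[L_\alpha]$ which generate $\tilde M$ on every chart that trivializes the $L_\alpha$.
\end{lemma}

\begin{proof}
Choose a dense affine open subset of $X\setminus\Delta$ over which the gerbe is trivial. There $\cM$ comes from a $p$-torsion free coherent crystal $E^\circ$ \cite[Th\'eor\`eme 2.4.2]{Be}. After adding its translates, we may assume it is stable under the finite group of the gerbe. On each chart let $E\subset M$ consist of the elements whose restrictions lie in $E^\circ$. This is a finite $A$-lattice, compatible with \'etale localization. By \eqref{sum}, $E\otimes\tilde A$ consists of the elements of $\tilde M$ whose restrictions lie in the value of $E^\circ$. So these modules glue to a $p$-torsion free, $p$-adically complete sheaf $\tilde E$. Moreover $\tilde E/p=G\otimes\cO^{\perf}$, where $G=E/p$ is a coherent sheaf on $\cX$.

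Resolve $G$ by finite sums $G_i$ of line bundles, and write $G_0=\bigoplus L_\alpha^{-1}$. Twist the $L_\alpha$ by a sufficiently ample bundle on $X$, and repeat each of them several times. Then sections of the sheaves $G\otimes L_\alpha$ still generate $G$, and all summands of $G_i\otimes L_\alpha$ with $i\le n$ are ample. Frobenius is flat, so Serre vanishing gives
$$H^1(\cX,G\otimes L_\alpha\otimes\cO^{\perf})=\varinjlim_eH^1(\cX,F^{e*}(G\otimes L_\alpha))=0 .$$
Hence our sections lift modulo all powers of $p$ to $\tilde E\otimes[L_\alpha]$. The lifts generate by Nakayama's lemma.
\end{proof}

Apply the lemma also to the dual of $\cM$, and let $\alpha$ now run over all pairs of a section $e_\alpha$ and a dual section $e'_\alpha$. After trivializing $a^*L'_\alpha\otimes b^*L_\alpha$ we obtain
$$u_\alpha=\langle a^*e'_\alpha,\,U_a(b^*e_\alpha)\rangle\in\BB(P_a).$$
A change of trivialization multiplies $u_\alpha$ by the Teichm\"uller lift of a unit of $P_a$. So for a valuation $v$ on $P_a$ with all $v(y_i)>0$, the number
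$$\psi_a(v)=-\min_\alpha\tilde v(u_\alpha)$$
is well defined. It decreases when $v$ increases. On each chart it differs from $-\tilde v(U_a)$ by an amount bounded independently of $a$ and $v$. We fix a finite atlas of charts which trivialize all the $L_\alpha$ and $L'_\alpha$.

\subsection{Two estimates}
Let $\lambda_0$ and $\lambda_1$ be the smallest and the largest generic slope of $\cM$, and put $\lambda=\lambda_1-\lambda_0$.

\begin{proposition}\label{lower}
If $\cM$ is irreducible, there is a constant $c_0$ such that
$$\psi_a(\rho\ord)\ge\lambda\log_p(1/\rho)-c_0$$
for all $0<\rho\le1$ and all field-valued points $a$ over $X^\circ$.
\end{proposition}

\begin{proof}
We may extend the field of $a$, and we may work on a chart $V$ which is an open subset of $X^\circ$. There $\cM$ has a slope filtration \cite[Corollary 2.6]{Ts1}. It splits over $\tilde A[1/p]$, compatibly with $\Phi$, because Frobenius or its inverse is topologically nilpotent on the homomorphisms between pieces of different slopes. Let $\pi_0$ and $\pi_1$ be the projectors of $\tilde M$ onto the summands of slopes $\lambda_0$ and $\lambda_1$. Put $U'_a=a^*\pi_0\circ U_a\circ b^*\pi_1$.

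Suppose $U'_a=0$ for some $a\in V(k)$. Take coordinates which vanish at $a$, so that $\eta_i=[y_i]$. Then $U_a(m)$ is a series with integral exponents for each $m\in M$. The kernel $N\subset M$ of $a^*\pi_0\circ U_a$ is stable under $\nabla$ and $\Phi$. It is not all of $M$, since $U_a$ is the identity at $y=0$. Write an element of $\pi_1\tilde M$ as $\sum m_\beta[x^\beta]$, using \eqref{sum}. Then
$$\sum_\beta a^*\pi_0(U_a(m_\beta))\,[y^\beta]=0 .$$
The $\beta$ are distinct modulo $\mathbb Z^n$, so every $m_\beta$ lies in $N$. Thus $(M/N)^\vee$ is a nonzero convergent subobject of $\cM^\vee|_V$ in which the slope $-\lambda_1$ does not occur. But the overconvergent object $\cM^\vee|_V$, taken with the action of the finite group of the gerbe, is irreducible. It is therefore a sum of isomorphic irreducible objects, and each of them has the slope $-\lambda_1$. This contradicts Theorem \ref{hull}.

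Expand $U'$ over the universal point $S=\bar A$. The expansion shows that $w_1(U'_a)<l$ is an open condition on $a\in V$. As $l$ grows, these open sets contain all closed points, so one of them is $V$. Hence $w_1(U'_a)$ is bounded above uniformly in $a$.

Finally, $U'_a$ also satisfies \eqref{frob}. Put $e=\lfloor\log_p(1/\rho)\rfloor$ and apply \eqref{DM} to the two summands. We get
$$w_1(U'_a)\ge w_{p^e\rho}(U'_a)=w_\rho(\varphi^eU'_a)\ge w_\rho(U'_a)+\lambda e-O(1).$$
Since $w_\rho(U'_a)\ge w_\rho(U_a)-O(1)$, the assertion follows.
\end{proof}

\begin{proposition}\label{upper}
Suppose $\lambda_0=0$. Let $D\subset X$ be a closed subset, with ideal $I_D$, on which all slopes are positive. For every $c$ there is $\tau\ge1$ with the following property. Let $a$ be a point of a chart of the atlas, let $0<\rho\le1/\tau$, and let $v$ be a valuation on $P_a$ with all $v(y_i)\ge\rho$ and $v(a^*I_D)\ge\tau\rho$. Then
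$$\psi_a(v)\le\lambda\log_p(1/\rho)-c .$$
\end{proposition}

\begin{proof}
Let $c'$ be a large integer. By \eqref{DM} on the components of $D$, there is an $l$ such that $\Phi_l$ is divisible by $p^{c'}$ over $D$. The finitely many digits of $\Phi_l$ which belong to lower powers of $p$ vanish over $D$, so they have powers in $I_D\bar A$. Hence there is $\tau\ge p^l$ such that $\tilde v'(a^*\Phi_l)\ge c'$ for every valuation $v'$ with $v'(a^*I_D)\ge p^{-l}\tau$.

Put $e=\lceil\log_p(1/\rho)\rceil\ge l$. By \eqref{frob},
$$U_a=a^*\Phi_{e-l}\circ\varphi^{e-l}(a^*\Phi_l)\circ\varphi^e(U_a)\circ b^*\Phi_e^{-1}.$$
By \eqref{DM}, the first factor has $\tilde v\ge-O(1)$ and the last has $\tilde v\ge-\lambda e-O(1)$. The second has $\tilde v\ge c'$, as we see by taking $v'=p^{e-l}v$. The third has $\tilde v\ge w_1(U_a)$, which is bounded below by its value at the universal point. The implied constants do not depend on $c'$, so a large $c'$ gives the result.
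\end{proof}

\section{Bounded curves}

In this section we collect the curves along which the solutions are bounded into a family, and we construct functions on its fibers. We write $k'$ for an algebraically closed extension of $k$.

\subsection{Basic properties}
Let $\Gamma$ be a smooth connected curve over $k'$ with a nonconstant map to the interior of $\cX_{k'}$. A point $z\in\Gamma(k')$ with image $a$ gives a map $P_a\to\widehat\cO_{\Gamma,z}=k'[[t]]$, and hence a valuation $\ord_z$ on $P_a$. We say that $\Gamma$ is \emph{bounded} at $z$ if $\sup_{\rho>0}\psi_a(\rho\ord_z)<\infty$. Equivalently, the Taylor matrix $\sum_l(\nabla(\partial_t)^l/l!)(z)\,t^l$ of $\cM|_\Gamma$ has bounded coefficients.

This condition does not depend on $z$. Indeed, the determinant of the matrix has no zero on the open disc. So if the matrix is bounded, it trivializes the connection over $W(k')[[t]][1/p]$. The operators $\nabla(\partial_t)^l/l!$ are then uniformly bounded over this ring. The ring induces the $p$-adic norm on the lift of any affine neighborhood of $z$ with coordinate $t$, so $\Gamma$ is bounded at all points of such a neighborhood. The condition is also unchanged by extending $k'$ and by finite covers, which only rescale $\ord_z$. It is therefore a property of the closure of the image of $\Gamma$ in $X_{k'}$. We call such a closure a \emph{bounded curve}.

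\begin{lemma}\label{bdd}
\begin{enumerate}
\item The Newton polygon is constant on a bounded curve.
\item Every irreducible component of a flat limit of a bounded curve is bounded or is contained in $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Cover the curve by a smooth projective curve which maps to $\cX$. The irreducible subquotients of the pull-back of $\cM$ have bounded Taylor matrices. By Proposition \ref{lower} they are generically isoclinic, so they are isoclinic everywhere.

(2) Write the limit over $S=k'[[\pi]]$, and let $\Gamma_0\not\subset\Delta$ be a component of the special fiber. Use a finite cover of $\cX$ by a projective scheme, and semistable reduction. After a finite extension of $S$, we get a semistable curve over $S$ which maps to $\cX$ and covers the family. Take a section through a general point of a component above $\Gamma_0$. Pull $U$ back to the formal neighborhood $S[[t]]$ of this section, and write it as $\sum c_\beta[t^\beta]$. Boundedness of the generic fiber says that $\inf\ord_pc_\beta>-\infty$. This persists under $S^{\perf}\to k'$.
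\end{proof}

\subsection{A family of equivalence classes}

\begin{proposition}\label{family}
Suppose the Newton polygon is constant on each component of $\Delta$, and let $x_1\in X(k)$. There are a smooth projective curve $B$ over some $k'$, a point $o\in B(k')$ and an integral closed subscheme $Z\subset B\times X$ which dominates $B$, such that:
\begin{enumerate}
\item the geometric generic fiber $T$ contains every bounded curve over $\overline{k'(B)}$ which meets it;
\item the Newton polygon on $T$ is the generic one, and on $Z_o$ it is that of $x_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a curve $B\to X_{k'}$ through $x_1$ and through a point above the generic point of $X$. Let $x_0\in X(\overline{k'(B)})$ be its geometric generic point.

Let $\Sigma$ be a finite set of bounded curves over $\overline{k'(B)}$. The closures of their points in the Hilbert scheme of $X/k$ give a proper family of connected curves. We use the quotient theorem of Campana and Koll\'ar--Miyaoka--Mori \cite[IV, Theorem 4.16]{Ko}. It gives a proper morphism, defined on a dense open subset of $X$, whose geometric fibers are classes of points joined by chains from this family. Its generic fiber is normal and geometrically connected, hence geometrically irreducible. So the class $T_\Sigma$ of $x_0$ is closed and irreducible. The sets $T_\Sigma$ increase with $\Sigma$, and hence there is a largest one, $T=T_\Sigma$. It satisfies (1).

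After replacing $B$ by a finite cover, $T$ is defined over $k'(B)$. Let $Z$ be its closure, and let $o$ be a point above $x_1$. The pairs joined by a chain of given length form a closed subset of $X\times X$. Hence every point of $Z_o$ is joined to $x_1$. By Lemma \ref{bdd} and the hypothesis on $\Delta$, the Newton polygon is constant along chains. This proves (2).
\end{proof}

\subsection{Functions on the fibers}
For a smooth projective curve $C\to Z$ which is finite over $B$, put $Z_C=C\times_BZ\subset C\times X$. The graph of $C\to X$ gives a rational point $x$ of the generic fiber of $Z_C$.

\begin{proposition}\label{fiber}
There is a constant $c>0$ such that for every $j\ge1$ there exist
\begin{enumerate}
\item a smooth projective curve $C\to Z$, of some degree $d\ge1$ over $B$;
\item a line bundle $L$ on $C\times X$ of degree at most $cd$ on the graph;
\item sections $s_l\in H^0(Z_C,L)$ which, on the generic fiber, vanish to order at least $j$ at $x$ and have only finitely many common zeros.
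\end{enumerate}
\end{proposition}

\begin{proof}
Let $H$ be very ample on $X$, and let $F$ be a fiber of $Z\to B$. Let $\theta\ge0$ be the infimum of $(H\cdot C)/(F\cdot C)$ over the curves in $Z$ which are finite over $B$. On $Z$ the class $H-\theta F$ is nef and $H+F$ is ample. By Fujita's vanishing theorem \cite{Fu} there is $m_0$ such that $H^1(Z,m_0(H+F)+N)=0$ for all nef line bundles $N$. For $m\ge\max\{m_0,j\}$ put
$$L_m=mH-\bigl(\lfloor(m-m_0)\theta\rfloor-m_0-1\bigr)F,\qquad Q=H^0(Z,L_m).$$
Then $H^1(Z,L_m-F')=0$ for every closed fiber $F'$. So $Q$ spans the sections of $mH$ on the generic fiber. Choose $C$ with $H\cdot C\le(\theta+1/m)d$, where $d=F\cdot C$. After composing with a power of Frobenius we may assume $d\ge2g(C)$. We have
$$L_m\cdot C\le(m_0\theta+m_0+3)d .$$

Let $\mathcal G$ be a coherent sheaf on $Z$. The degree of $\mathcal G|_C$ modulo torsion is at most a constant times $(H+F)\cdot C$, for all curves $C\to Z$. Indeed, on an integral closed subscheme, $\mathcal G$ has a generically bijective map to a sum of powers of $\cO(H+F)$. This handles the curves which meet a dense open subset of it, and Noetherian induction handles the others.

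Apply this to the relative principal parts of order $j-1$ of $Z/B$. Let $\mathcal J$ be the sheaf on $C$ of $(j-1)$-jets of $L_m$ along the fibers, modulo torsion. It follows that $\mathcal J$ has rank at most $c_j$ and degree at most $c_jd$, with $c_j$ independent of $m$ and $C$.

The map $Q\otimes\cO_C\to\mathcal J$ is generically surjective. Its kernel $\mathcal K$ therefore has degree at least $-c_jd$, and all its Harder--Narasimhan slopes are at most $0$. So the step $\mathcal K'$ of its filtration with slopes at least $-d$ has corank at most $c_j$ in $\mathcal K$, and at most $2c_j$ in $Q\otimes\cO_C$. A curve in the generic fiber imposes at least $m+1$ conditions on $Q$. Hence, if $m\ge2c_j$, the generic fiber of $\mathcal K'$ has finite base locus.

Let $L'$ be a line bundle of degree $2d$ on $C$. All slopes of $\mathcal K'\otimes L'$ are at least $2g(C)$, so it is globally generated. Its sections give the $s_l$, with $L=L'\otimes L_m$.
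\end{proof}

\section{An estimate of the canonical degree}

In this section we bound $(K_X+\Delta)\cdot C$ from below by the number of jumping points on $C$.

\subsection{Statement}
Suppose that $\cM$ is irreducible, $\lambda_0=0$ and $\lambda>0$. Let $D$ be as in Proposition \ref{upper}. Consider a smooth projective curve $C\to X_{k'}$, with function field $\kappa$, whose generic point $x\in X(\kappa)$ lies in $X^\circ$. For a closed point $z\in C$ let $\nu_z$ be the order of $I_D\cO_C$ at $z$, and put $\nu(C)=\sum\nu_z$.

\begin{theorem}\label{estimate}
There is $\epsilon>0$, depending only on $\cM$ and $D$, with the following property. Let $C$ be as above, and let $Z_C\subset C\times X$ be a closed subscheme which contains the graph. Suppose that its generic fiber $T$ contains, over $\bar\kappa$, all bounded curves through $x$. Suppose that $L$, $s_l$ and $j$ satisfy condition {\rm(3)} of Proposition \ref{fiber}, and that $L$ has degree at most $\chi j$ on the graph, where $\chi\ge0$. Then
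$$\frac{(K_X+\Delta)\cdot C}{n+1}\ \ge\ \epsilon\,\nu(C)-\chi .$$
\end{theorem}

A finite cover of $C$ multiplies all terms by its degree. So we may assume that $C$ maps to $\cX$ and lifts Zariski locally to the atlas, and that $x$ lifts to a chart $V\subset X^\circ$ which trivializes the $L_\alpha$ and $L'_\alpha$.

Let $\cO$ be the local ring of $X_\kappa$ at $x$. Its completion is $R=P_x=\kappa[[y]]$, where the coordinates $y_i\in\cO$ come from $V$. Let $\fm$ be the maximal ideal of $R$, and write $\psi=\psi_x$. All valuations on $R$ below satisfy $v(\fm)>0$. For a closed point $z$ of $C$, with uniformizer $\pi_z$, the disc attached to $\Spec\cO_{C,z}$ is a subring
$$R_z=\cO_{C,z}[[y']]\subset R .$$
It contains the local ring of $C\times X$ at the point of the graph above $z$. For almost all $z$ we use the chart $V$, so that $y'=y$.

We say that $g\in\cO$ has \emph{height} at most $c$ if there are units $\varepsilon_z\in R^\times$, almost all equal to $1$, such that
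$$\varepsilon_zg\in R_z\ \text{ for all }z,\qquad\sum_z\ord_z\varepsilon_z(0)\le c .$$
Clearing denominators shows that every element of $\cO$ has finite height. Bounds for heights add under products. If $\Theta$ is a fixed effective divisor on $C$, a polynomial in $y$ of degree at most $m$ with coefficients in $H^0(C,m\Theta)$ has height $O(m)$.

\subsection{Digits of the solutions}
Fix a positive integer $h$. For $\rho>0$, let $u^\rho_\alpha$ be the sum of the finitely many terms $c_\beta[y^\beta]$ of $p^hu_\alpha\in\BB(R)$ with $w_\rho<1$. Write $u^\rho_\alpha=\sum_ip^{-i}[t_{\alpha i}]$. Only finitely many of the $t_{\alpha i}\in\kappa[y]^{\perf}$ with $i\ge1$ are nonzero. We call these the \emph{digits of precision $\rho$}. If $v(\fm)\ge\rho$, then $\tilde v(p^hu_\alpha-u^\rho_\alpha)\ge1$, and hence
\begin{equation}\label{level}
\psi(v)\le h\iff v(t_{\alpha i})\ge i\ \text{ for all }\alpha\text{ and all }i\ge1 .
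\end{equation}
The same construction in $\BB(R_z)$ gives $t^{(z)}_{\alpha i}\in R_z^{\perf}$. These satisfy the analogue of \eqref{level} for valuations on $R_z$ with all $v(y'_i)\ge\rho$.

\begin{lemma}\label{poles}
There is an effective divisor $\Theta\ne0$ on $C$, independent of $\rho$, such that the coefficient of $y^\beta$ in each $t_{\alpha i}$ has poles bounded by $(1+|\beta|)\Theta$.
\end{lemma}

\begin{proof}
There is no pole at the points where we use the chart $V$. At each of the finitely many other points $z$, the $y'_i$ and the units which compare the trivializations are algebraic power series in $y$. By Eisenstein's theorem they converge $\pi_z$-adically near the origin. So for large $s$ we have $[\pi_z^s]u_\alpha\in\BB(\cO_{C,z}[[y/\pi_z^s]])$. By the uniqueness of expansions the same holds for $u^\rho_\alpha$. Therefore $\pi_z^st_{\alpha i}\in\cO_{C,z}[y/\pi_z^s]^{\perf}$.
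\end{proof}

\subsection{Auxiliary functions}

\begin{lemma}\label{siegel}
Let $Y\not\subset T$ be an integral closed subscheme of $X_\kappa$ through $x$, with prime ideal $\fp\subset\cO$, and let $\delta>0$. There are arbitrarily large integers $J$, numbers $\rho>0$ and elements $g\in\cO\setminus\fp$ of height at most $\delta J$ such that
$$v(g)\ge\min\{J\rho,\ Jv(\fm),\ v(\fp)\}\qquad\text{whenever }\psi(v)\le h .$$
\end{lemma}

\begin{proof}
Let $\tilde Y$ be the normalized blow-up of $Y$ at $x$. Its exceptional prime divisors $E_l$ give the Rees valuations $v_l$. We regard them as valuations on $R$, normalized by $v_l(\fm)=1$.

We claim that $\psi(\rho v_l)\to\infty$ as $\rho\to0$. Suppose not. For a closed point $x'\ne x$ of $Y$, take an integral curve in $\tilde Y$ through a point above $x'$ and through a point of $E_l$ at which $\tilde Y$ is regular. A geometric branch at the second point gives a valuation which is at least $v_l$. By the monotonicity of $\psi$, we get a bounded curve through $x$ and through a point above $x'$. So $x'\in T$ for all $x'$, a contradiction.

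Fix $\rho_1$ with $\psi(\rho_1v_l)>h$ for all $l$. Let $\rho\le\rho_1$, and let $N$ be a large and sufficiently divisible integer. Let $f\in\kappa[y]$ be a general $k'$-linear combination of the powers $t_{\alpha i}^{N/i}$ of the digits of precision $\rho$. By \eqref{level}, $v_l(f)<N/\rho_1$ for all $l$. Also $v(f)\ge N$ if $\psi(v)\le h$ and $v(\fm)\ge\rho$. The condition $\psi(v)\le h$ is preserved when $v$ is multiplied by a number at least $1$. So, with $J=N/\rho$,
\begin{equation}\label{fsmall}
v(f)\ge J\min\{\rho,v(\fm)\}\qquad\text{whenever }\psi(v)\le h .
\end{equation}

By Rees's theorem \cite[Theorem 9.1.2]{SH}, there is $l_0$ such that an element with all $v_l\ge s+l_0$ lies in $\fp R+\fm^s$. Fix an integer $c_1\ge1+1/\rho_1$. If $N\ge l_0$, then for $f'\in R$ and $s\ge c_1N$ we have
\begin{equation}\label{colon}
ff'\in\fp R+\fm^s\ \Longrightarrow\ f'\in\fp R+\fm^{s-c_1N}.
\end{equation}

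We now count dimensions over $k'$. Put
$$\mathcal A_s=\bigoplus_{\beta\in\mathbb N^n}H^0(C,(s+|\beta|)\Theta)\,y^\beta .$$
Then $\mathcal A_s\mathcal A_{s'}\subset\mathcal A_{s+s'}$, and $f\in\mathcal A_N$ by Lemma \ref{poles}. Let $d(s)$ be the dimension of the image of $\mathcal A_s$ in $R/(\fp R+\fm^s)$, and let $r=\dim Y$. This image is spanned by polynomials of degree less than $s$ with coefficients in $H^0(C,2s\Theta)$. The function field of $Y$ has transcendence degree $r+1$ over $k'$, so $d(s)\le c_2s^{r+1}$ for some $c_2$. By \eqref{colon}, the image of $\mathcal A_s$ in $R/(\fp R+\fm^s+fR)$ has dimension at most $d(s)-d(s-c_1N)$.

Take $\rho=1/(c_1I)$ for a large integer $I$, so that $J=Ic_1N$. Sum the differences over $s=J+ic_1N$ with $1\le i\le I$. We find $s\ge J$ for which the last image has dimension at most $c_2(2J)^{r+1}/I$.

Choose $r$ of the $y_i$ which are algebraically independent over $\kappa$ on $Y$. Fix $0<\delta'<1$ and put $m=\lfloor\delta'J\rfloor$. The polynomials of degree at most $m$ in these $y_i$, with coefficients in $H^0(C,m\Theta)$, form a subspace of $\mathcal A_s$. It has dimension at least $c_3m^{r+1}$ and meets $\fp$ only in $0$. The positive constants $c_2$ and $c_3$ do not depend on $I$ or $N$. So for large $I$ this subspace contains a nonzero element $g$ of $\fp R+\fm^J+fR$. Its height is $O(\delta'J)$, which is at most $\delta J$ if $\delta'$ was chosen small. The required inequality follows from \eqref{fsmall}.
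\end{proof}

We also need a standard fact about integral closures.

\begin{lemma}\label{rees}
Let finitely many $\phi_i\in\fm$ generate an $\fm$-primary ideal, and give them weights $\gamma_i\in\frac1N\mathbb Z_{>0}$. Put
$$\mathcal V=\{v\mid v(\phi_i)\ge\gamma_i\text{ for all }i\},\qquad\fa_\gamma=\{f\in R\mid v(f)\ge\gamma\text{ for all }v\in\mathcal V\}.$$
There are finitely many polynomials $\xi\in\kappa[y]$, each with a weight $\gamma(\xi)\in\frac1N\mathbb Z_{\ge0}$ and with $\xi\in\fa_{\gamma(\xi)}$, such that for all $\gamma\in\frac1N\mathbb Z$ the ideal $\fa_\gamma$ is generated by the monomials $\xi\prod\phi_i^{e_i}$ of weight at least $\gamma$.
\end{lemma}

\begin{proof}
Let $\mathsf T$ be a variable. By the valuative criterion, $\bigoplus_{l\ge0}\fa_{l/N}\mathsf T^l$ is the normalization of the algebra $R[\phi_i\mathsf T^l\mid l\le N\gamma_i]$. It is finite over this algebra because $R$ is excellent. Each $\fa_\gamma$ contains a power of $\fm$, so it is generated by polynomials.
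\end{proof}

\subsection{Proof of Theorem \ref{estimate}}
Let $c_0$ be as in Proposition \ref{lower}. Let $\tau$ be given by Proposition \ref{upper} for $c=c_0+\lambda\log_p16$. We shall prove the theorem with $\epsilon=2^{1-n}/\tau$.

\smallskip
\noindent$1^\circ$ \emph{The jumping points.}
Fix $\delta>0$ and a large $h$. Let $\Lambda$ be the largest integer with $\psi(\ord/\Lambda)\le h$. It exists by Proposition \ref{lower}, and it tends to infinity with $h$. We assume $16\Lambda\ge\tau$. If $\nu_z>0$, let $v_z$ be the monomial valuation on $R_z$ with
$$v_z(y'_i)=\frac1{16\Lambda},\qquad v_z(\pi_z)=\frac{\tau}{16\Lambda\nu_z}.$$
By the two propositions,
\begin{equation}\label{gain}
\psi(v_z)\le\lambda\log_p\Lambda-c_0\le\psi(\ord/\Lambda)\le h,
\end{equation}
where the first $\psi$ is that of the disc $R_z$.

\smallskip
\noindent$2^\circ$ \emph{Cutting out $T$.}
We construct $g_1,g_2,\ldots\in\cO$ inductively. Let $\fr_i$ be the radical of $(g_1,\dots,g_i)$, with $\fr_0=0$. Suppose $\fr_{i-1}$ has a minimal prime $\fp$ whose variety is not contained in $T$. Choose $g'\notin\fp$ in all the other minimal primes. Put $g_i=g'g$, where $g$ is given by Lemma \ref{siegel}. By taking $J=J_i$ large and the constant $\delta$ of that lemma small, we can arrange that $g_i$ has height at most $2^{-i}\delta J_i$. Since $g'\fp\subset\fr_{i-1}$, there is $\rho_i>0$ with
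\begin{equation}\label{gsmall}
v(g_i)\ge\min\{J_i\rho_i,\ J_iv(\fm),\ v(\fr_{i-1})\}\qquad\text{whenever }\psi(v)\le h .
\end{equation}
In particular $g_i\in\fm$. The ideals $\fr_i$ increase strictly, so the process ends with an $\fr_r$ which contains the ideal of $T$. Trivialize $L$ at $x$, and lift the $s_l$ to elements of $\cO\cap\fm^j$. Then the $g_i$ and the $s_l$ generate an $\fm$-primary ideal.

\smallskip
\noindent$3^\circ$ \emph{The filtration.}
Choose successively rational numbers $\gamma_1,\dots,\gamma_{r+1}$ in $(0,1/(16\Lambda)]$, so small that $2\gamma_i\le J_i\rho_i$ for $i\le r$ and that
\begin{equation}\label{weights}
v(g_l)\ge\gamma_l\text{ for all }l<i\quad\Longrightarrow\quad v(\fr_{i-1})\ge2\gamma_i .
\end{equation}
Give $g_i$ the weight $\gamma_i$, and give each $s_l$ the weight $\gamma_{r+1}$. Choose $0<\rho\le1/(16\Lambda)$ such that the inequalities $v(g_i)\ge\gamma_i$ and $v(s_l)\ge\gamma_{r+1}$ together imply $v(\fm)\ge\rho$.

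Take the digits of precision $\rho$. Only finitely many charts occur, so there is a power $q$ of $p$ with $t_{\alpha i}^q\in R$ and $(t^{(z)}_{\alpha i})^q\in R_z$ for all $\alpha$, $z$ and $i\ge1$. Give $t_{\alpha i}^q$ the weight $qi$. Let $N\ge1/\rho$ be a common denominator of the weights. Apply Lemma \ref{rees} to the family $(t_{\alpha i}^q,g_i,s_l)$, and let $\mathcal V$, $\fa_\gamma$ and $\xi$ be as there. By \eqref{level}, every $v\in\mathcal V$ satisfies $v(\fm)\ge\rho$ and $\psi(v)\le h$. In particular $\fm\subset\fa_{1/N}$.

Apply \eqref{level} also to $\ord/\Lambda$ and to $\ord/(\Lambda+1)$. This gives
\begin{equation}\label{orders}
\ord t_{\alpha i}\ge i\Lambda\ \text{ for all digits},\qquad\ord t_{\alpha i}<2i\Lambda\ \text{ for some digit}.
\end{equation}

\smallskip
\noindent$4^\circ$ \emph{Local representatives.}
Let $\phi$ be one of $t_{\alpha i}^q$, $g_i$, $s_l$, $\xi$, and let $\gamma$ be its weight. For each $z$ we find $\phi^{(z)}\in R_z$ and $\varepsilon_z\in R^\times$ with
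\begin{equation}\label{rep}
\phi^{(z)}\equiv\varepsilon_z\phi\equiv\varepsilon_z(0)\,\phi\pmod{\fa_{\gamma+1/N}} .
\end{equation}
The second congruence is automatic, since $\fm\subset\fa_{1/N}$. We call $\sum_z\ord_z\varepsilon_z(0)$ the \emph{cost} of $\phi$.

For $g_i$ and $\xi$ we use the definition of height. So $g_i$ costs at most $2^{-i}\delta J_i$, and $\xi$ has finite cost.

For $s_l$ we trivialize $L$ at the point of the graph above $z$, and we lift $s_l$ to the local ring there. The first congruence holds modulo the ideal of $T$, which lies in $\fa_{2\gamma_{r+1}}$ by \eqref{weights}. The cost is the degree of $L$ on the graph, which is at most $\chi j$.

For the digits, the coefficient $u_\alpha$ computed at $z$ equals $[\varepsilon]u_\alpha$, where $\varepsilon\in R^\times$ is the transition unit. For $v\in\mathcal V$, apply Lemma \ref{digit} to $[\varepsilon]u^\rho_\alpha$ and to the truncation at $z$. It gives $v(t^{(z)}_{\alpha i}-\varepsilon t_{\alpha i})\ge i+1$. So $(t^{(z)}_{\alpha i})^q$ satisfies \eqref{rep}. The cost is $q\deg(L_\alpha\otimes L'_\alpha)|_C$. This is at most $qc_C$, where $c_C\ge0$ is independent of $h$ and $\delta$. Moreover, \eqref{gain} and the analogue of \eqref{level} for $R_z$ give
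\begin{equation}\label{divisible}
v_z(t^{(z)}_{\alpha i})\ge i\qquad\text{if }\nu_z>0 .
\end{equation}

\smallskip
\noindent$5^\circ$ \emph{A basis of the jets.}
Now let $m\to\infty$ with all previous choices fixed, and put $\ell_m=\dim_\kappa R/\fm^m$. By Lemma \ref{rees}, $R/\fm^m$ has a basis of monomials $\mu$ which is adapted to the filtration. This means that the basis monomials of weight $\gamma$ form a basis of $(\fa_\gamma+\fm^m)/(\fa_{\gamma+1/N}+\fm^m)$.

A basis monomial is not in $\fm^m$. By \eqref{orders} it has fewer than $m/(q\Lambda)$ factors $t_{\alpha i}^q$. It has fewer than $m/j$ factors $s_l$.

To bound the exponent $e$ of $g_i$, enlarge the family by $y_1,\dots,y_n$, each with weight $2\gamma_i/J_i$. On the resulting smaller set of valuations, \eqref{gsmall} and \eqref{weights} give $v(g_i)\ge2\gamma_i$. Apply Lemma \ref{rees} to the enlarged family. Modulo $\fm^m$, only monomials with fewer than $m$ of the new factors survive. Hence
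$$g_i^e\in\fa_{2\gamma_ie-2\gamma_im/J_i-O(1)}+\fm^m .$$
The weight of $g_i^e$ is $\gamma_ie$, and the basis is adapted. So $e\le2m/J_i+O(1)$. Altogether, each basis monomial costs at most
\begin{equation}\label{cost}
m\,(c_C/\Lambda+\chi+2\delta)+O(1).
\end{equation}

By \eqref{orders}, a power of one of the $t_{\alpha i}^q$ has order at most $m/2$ and weight at least $m/(4\Lambda)-O(1)$. It generates an ideal of $R/\fm^m$ of dimension at least $2^{-n}\ell_m$. So at least $2^{-n}\ell_m$ basis monomials have weight at least $m/(4\Lambda)-O(1)$. We call these \emph{heavy}.

Let $\mu^{(z)}\in R_z$ be the product of the representatives of the factors of $\mu$. In a basis monomial the factors $g_i$ and $s_l$ have total weight at most $m/(16\Lambda)$. So if $\mu$ is heavy and $\nu_z>0$, then \eqref{divisible} gives $v_z(\mu^{(z)})\ge3m/(16\Lambda)-O(1)$. The coefficients of $\mu^{(z)}$ in degrees less than $m$ then have $v_z\ge m/(8\Lambda)-O(1)$. In other words, they vanish at $z$ to order at least
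\begin{equation}\label{heavy}
2m\nu_z/\tau-O(1).
\end{equation}

\smallskip
\noindent$6^\circ$ \emph{The determinant.}
The lattices $R_z/(y')^m$ in $R/\fm^m$ define a vector bundle $\mathcal J_m$ on $C$. It is filtered with quotients $\operatorname{Sym}^i\Omega^1_X(\log\Delta)|_C$ for $0\le i<m$. Therefore
$$\deg\mathcal J_m=\ell_m\,\frac{m-1}{n+1}\,(K_X+\Delta)\cdot C .$$

On the other hand, $\bigwedge\mu$ is a nonzero rational section of $\det\mathcal J_m$. By \eqref{rep}, the matrix which expresses the $\mu^{(z)}$ in terms of the $\mu$ is triangular. Its diagonal entries are the corresponding products of the $\varepsilon_z(0)$. Hence $\deg\mathcal J_m$ equals $\sum_z\ord_z\bigwedge\mu^{(z)}$ minus the total cost of the basis. Each $\bigwedge\mu^{(z)}$ is regular at $z$. So \eqref{cost} and \eqref{heavy} give
$$\deg\mathcal J_m\ge m\ell_m\Bigl(\frac{2^{1-n}}{\tau}\,\nu(C)-\frac{c_C}{\Lambda}-\chi-2\delta\Bigr)-O(\ell_m).$$
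Divide by $m\ell_m$ and let $m\to\infty$. Then let $\delta\to0$ and $h\to\infty$. \qed

\section{Constancy of Newton polygons and isotriviality}

In this section we prove the results stated in the introduction.

\subsection{Constancy}

\begin{theorem}\label{curve}
Let $\cM$ be a log $F$-isocrystal on $\cX$ whose Newton polygon is not constant on $X$. Then there is a curve $C\subset X$ on which the Newton polygon is not constant and which satisfies $(K_X+\Delta)\cdot C>0$.
\end{theorem}

\begin{proof}
We use induction on $n$; there is nothing to prove for $n=0$. For some exterior power of $\cM$, the smallest slope at some $x_1\in X(k)$ exceeds the smallest generic slope. Tensor with a constant isoclinic object so that the latter becomes $0$. Then take an irreducible subquotient in which the generic slope $0$ occurs. These operations preserve constancy along any curve. So we may assume that $\cM$ is irreducible, that $\lambda_0=0$, and that all slopes at $x_1$ are positive. Then $\lambda>0$.

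Suppose the Newton polygon is not constant on some component of $\Delta$. Then the induction hypothesis applies to the graded object of Section \ref{logsec} on that component, and the adjunction formula finishes the proof.

Otherwise take $Z\to B$ and $o$ as in Proposition \ref{family}. Let $D$ be the closure of the image of $Z_o$ in $X$. All slopes on $D$ are positive. Choose $l$ with $I_D^l\cO_Z\subset\cO_Z(-Z_o)$. Let $\epsilon$ and $c$ be the constants of Theorem \ref{estimate} and Proposition \ref{fiber}. Choose $j>cl/\epsilon$, and let $C\to Z$ be the curve of degree $d$ given by Proposition \ref{fiber}. Then $\nu(C)\ge d/l$.

The generic point of $C$ has the generic Newton polygon, and $C$ meets $D$. So $C$ does not map into $\Delta$, and its generic point lies in $X^\circ$. Theorem \ref{estimate} now gives
$$\frac{(K_X+\Delta)\cdot C}{n+1}\ge d\Bigl(\frac{\epsilon}{l}-\frac cj\Bigr)>0 .$$
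This curve is defined over $k'$. A general specialization to $k$ has the same degree and still meets both $X^\circ$ and $D$.
\end{proof}

We return to a general perfect field $k$, coefficient field $K$ and power $q=p^s$.

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety over $k$, and let $\Delta$ be a simple normal crossing divisor, possibly empty, such that $-(K_X+\Delta)$ is nef. Then every tame overconvergent $F$-isocrystal $\cM$ on $(X\setminus\Delta)/K$ has constant Newton polygons.
\end{theorem}

\begin{proof}
Extend $k$ to its algebraic closure. Restrict scalars from $K$ to $W(k)[1/p]$, and replace $\cM$ by $\bigoplus_{i=0}^{s-1}F^{i*}\cM$, which has a $p$-Frobenius structure. These steps preserve tameness and the slopes, and they multiply all multiplicities by one constant. By \cite[Theorem 6.4.5]{Ke1}, $\cM$ now extends to a log $F$-isocrystal on the stack of $d$-th roots of the components of $\Delta$, for some $d$ prime to $p$. Theorem \ref{curve} applies to it.
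\end{proof}

If $\Delta=\emptyset$, every convergent $F$-isocrystal is overconvergent and tame. So Theorem \ref{intro} is proved. For a semi-Abelian variety over $\bar k$, take its compactification as a $(\mathbb P^1)^r$-bundle over the Abelian quotient, on which $K_X+\Delta=0$.

\subsection{Isotriviality}\label{isotsec}
Let $X$ be a smooth projective variety over an algebraically closed field on which all convergent $F$-isocrystals have constant Newton polygons. Tsuzuki proved that every smooth proper family of connected curves over $X$ is then isotrivial, as is every polarized Abelian scheme with an ordinary fiber \cite[Theorems 1.5 and 4.2]{Ts1}. Together with Theorem \ref{main}, this proves Corollary \ref{isot}.

\subsection{Necessity of the hypotheses}\label{sharp}
Over $\bar k$ there are a smooth projective curve $C$ and an $F$-isocrystal $\cM$ on $C$ whose Newton polygon jumps at some point $z$ \cite[Section 4.5]{Ts1}.

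If $\deg L>2g(C)-2$, the ruled surface $\mathbb P(\cO_C\oplus L)$ has big anticanonical bundle, and the pull-back of $\cM$ has nonconstant Newton polygons. So ``nef'' cannot be replaced by ``big''.

Next, choose a function $f$ on $C$ which is regular and \'etale at $z$. Add the $p$-th power of a function with poles of high order exactly at the poles and ramification points of $f$. The sum is a finite \'etale map from an open neighborhood of $z$ onto $\mathbb A^1$. After a translation we may assume that $z$ does not map to $0$. The direct image of $\cM$ then gives an overconvergent $F$-isocrystal on $\mathbb G_m$ with nonconstant Newton polygons. So tameness cannot be omitted.

\begin{thebibliography}{BPZ}

\bibitem[BPZ]{BPZ} J.~Baudin, Zs.~Patakfalvi and Y.~Zhang, \emph{Hyperbolicity of moduli spaces of $K$-trivial varieties in positive characteristic}, arXiv:2612.50888.

\bibitem[Be]{Be} P.~Berthelot, \emph{Cohomologie rigide et cohomologie rigide \`a supports propres. Premi\`ere partie}, Pr\'epublication 96-03, Universit\'e de Rennes 1, 1996.

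\bibitem[Bo]{Bo} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001).

\bibitem[CH]{CH} J.~Cao and A.~H\"oring, \emph{Manifolds with nef anticanonical bundle}, J. Reine Angew. Math. \textbf{724} (2017).

\bibitem[CT]{CT} B.~Chiarellotto and N.~Tsuzuki, \emph{Log-growth filtration and Frobenius slope filtration of $F$-isocrystals at the generic and special points}, Doc. Math. \textbf{16} (2011).

\bibitem[DA1]{DA1} M.~D'Addezio, \emph{Slopes of $F$-isocrystals over abelian varieties}, Doc. Math. \textbf{28} (2023); arXiv:2101.06257.

\bibitem[DA2]{DA2} M.~D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. \textbf{198} (2023); arXiv:2012.12879.

\bibitem[EP]{EP} S.~Ejiri and Zs.~Patakfalvi, \emph{The Demailly--Peternell--Schneider conjecture is true in positive characteristic}, arXiv:2305.02157.

\bibitem[Fu]{Fu} T.~Fujita, \emph{Vanishing theorems for semipositive line bundles}, in Lecture Notes in Math. 1016, Springer, 1983.

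\bibitem[Ka]{Ka} N.~Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque \textbf{63} (1979).

\bibitem[Ke1]{Ke1} K.~Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals, I: Unipotence and logarithmic extensions}, Compos. Math. \textbf{143} (2007).

\bibitem[Ke2]{Ke2} K.~Kedlaya, \emph{Nonarchimedean geometry of Witt vectors}, Nagoya Math. J. \textbf{209} (2013).

\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Oh]{Oh} S.~Ohkubo, \emph{Logarithmic growth filtrations for $(\varphi,\nabla)$-modules over the bounded Robba ring}, Compos. Math. \textbf{157} (2021).

\bibitem[Ou]{Ou} W.~Ou, \emph{On generic nefness of tangent sheaves}, Math. Z. \textbf{304} (2023).

\bibitem[SH]{SH} I.~Swanson and C.~Huneke, \emph{Integral closure of ideals, rings, and modules}, Cambridge University Press, 2006.

\bibitem[Ts1]{Ts1} N.~Tsuzuki, \emph{Constancy of Newton polygons of $F$-isocrystals on Abelian varieties and isotriviality of families of curves}, J. Inst. Math. Jussieu \textbf{20} (2021); numbering as in arXiv:1704.00856.

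\bibitem[Ts2]{Ts2} N.~Tsuzuki, \emph{Minimal slope conjecture of $F$-isocrystals}, Invent. Math. \textbf{231} (2023).

\end{thebibliography}

\end{document}
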